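\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Fb}{\overline{\F}_p}
\newcommand{\tb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\des}{des}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cork}{cork}

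\title[Newton polygons and $a$-numbers]{Newton polygons and $a$-numbers of\\ principally polarized abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cA$ be the moduli space of principally polarized abelian varieties of dimension $g$ in characteristic $p$. For all $g$ and $p$ we describe the common refinement of its stratifications by Newton polygon and by $a$-number. Inside a Newton stratum, the locus of $a$-number $a$ is empty or of pure codimension $\lfloor a^2/4\rfloor$. Its closure in $\cA$ is the set where both invariants are at least as large, so Grothendieck's conjecture holds with a prescribed $a$-number. Away from the supersingular locus, the number of its irreducible components is an explicit binomial coefficient.

These results follow from the exact joint law of the two invariants for a random principally quasi-polarized Dieudonn\'e module over $\F_q$. The polygon is distributed as the convex hull of a random lattice path, and the $a$-number as the corank of a random matrix whose size is the number of peaks of the path. This answers two questions of Cais, Ellenberg and Zureick-Brown.

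The proof factors the count along the slope filtration and recovers the isoclinic term from the total. Purity of break points then turns the count into a description of the strata.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study how the Newton polygon and the $a$-number of a principally polarized abelian variety vary together in moduli. The loci on which both are constant form a stratification. We find the dimensions of its strata, their closure relations and, outside the supersingular locus, the number of their components (Theorem~\ref{thm:A}). The main step is an exact count of Dieudonn\'e modules over finite fields (Theorem~\ref{thm:B}), which also gives the limiting distribution of Newton polygons in large dimension (Theorem~\ref{thm:C}). Section~\ref{sub:method} outlines the argument.

\subsection{The two invariants}
Fix a prime $p$ and $g\ge1$. Let $\cA$ be the moduli space over $\Fb$ of principally polarized abelian varieties of dimension $g$ with a symplectic level structure, of some level at least $3$ and prime to $p$. It is smooth and irreducible of dimension $\binom{g+1}2$.

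A \emph{polygon} of height $h$ is a convex piecewise linear function $\nu\colon[0,h]\to\R$ with $\nu(0)=0$ and slopes in $[0,1]$, whose break points and end point lie in $\Z^2$. A polygon of height $2g$ is \emph{symmetric} if $\nu(2g-x)=\nu(x)+g-x$. It is \emph{ordinary} if its slopes are $0$ and $1$, and \emph{supersingular} if they all equal $1/2$. We order polygons pointwise, and for a symmetric polygon we put
\[
\ell(\nu)=\sum_{i=1}^g\lceil\nu(i)\rceil,\qquad \alpha(\nu)=2\nu(g).
\]

An abelian variety $A$ has a symmetric Newton polygon and an $a$-number $\dim\Hom(\alpha_p,A)$. Neither decreases under specialization. Let $\cA_{\nu,a}\subseteq\cA$ be the locally closed set on which they equal $\nu$ and $a$. Let $\cA_{\ge\nu,\ge a}$ be the closed set on which they are at least $\nu$ and at least $a$. We call $(\nu,a)$ \emph{admissible} if $1\le a\le\alpha(\nu)$, or if $\nu$ is ordinary and $a=0$.

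The Newton stratum of $\nu$ has codimension $\ell(\nu)$, and its closure is the union of the strata of the polygons $\nu'\ge\nu$ \cite{O1,O2}. The latter statement was conjectured by Grothendieck. Its proof goes through the case $a=1$: de Jong and Oort \cite{dJO} deform to $a\le1$ without changing the polygon, and Oort \cite{O1} computes the strata there. Chai and Oort \cite{CO} proved that the non-supersingular Newton strata are irreducible. For the supersingular polygon, Harashita \cite{Ha} determined the dimension and the components of $\cA_{\nu,a}$ for every $a$, building on \cite{LO}. For $a\ge2$ and general $\nu$ we know of no earlier formula for the dimension, the closure or the components.

\subsection{Main results}
For $1\le a\le j$ put
\begin{equation}\label{eq:C}
C(j,a)=\binom{\lfloor a/2\rfloor+\lfloor (j-a)/2\rfloor}{\lfloor a/2\rfloor},
\end{equation}
and put $C(0,0)=1$.

\begin{theorem}[Theorems~\ref{thm:closure} and~\ref{thm:components}]\label{thm:A}
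For every $p$ and $g$, the set $\cA_{\nu,a}$ is nonempty if and only if $(\nu,a)$ is admissible. In that case the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cA_{\nu,a}$ has pure codimension $\ell(\nu)+\lfloor a^2/4\rfloor$ in $\cA$.
\item The closure of $\cA_{\nu,a}$ is $\cA_{\ge\nu,\ge a}$.
\item If $\nu$ is not supersingular, then $\cA_{\nu,a}$ has exactly $C(\alpha(\nu),a)$ irreducible components.
\end{enumerate}
\end{theorem}
\noindent By (i), the codimension of $\cA_{\nu,a}$ in its Newton stratum does not depend on $\nu$. By (ii), a principally polarized abelian variety with invariants $(\nu_0,a_0)$ deforms to one with any admissible invariants $\nu\le\nu_0$, $a\le a_0$. In particular, either invariant can be lowered while the other is kept fixed. By (iii), a non-supersingular, non-ordinary stratum is irreducible exactly when $a$ is $1$, $\alpha(\nu)-1$ or $\alpha(\nu)$.

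We now state the count behind this theorem. Let $W=W(\F_q)$, with Frobenius $\sigma$, and let $M=W^{2g}$ carry the standard symplectic form. Denote by $\cD_g$ the set of $\sigma$-linear maps $F\colon M\to M$ with $\langle Fx,Fy\rangle=p\,\sigma\langle x,y\rangle$. These are the principally quasi-polarized Dieudonn\'e module structures on $M$. Each has a Newton polygon $\nu(F)$ and an $a$-number
\[
a(F)=\dim_{\F_q}M/(FM+VM),\qquad V=pF^{-1}.
\]
The set $\cD_g$ is one double coset of $\Sp_{2g}(W)$, so it has a unique bi-invariant probability measure. This is the random Dieudonn\'e module of Cais, Ellenberg and Zureick-Brown \cite{CEZ}, who computed the laws of its $a$-number and its $p$-corank.

For a word $w\in\{0,1\}^h$, let $\nu(w)$ be the lower convex hull of the points $(i,w_1+\dots+w_i)$, $0\le i\le h$. Let $\des(w)$ be the number of \emph{descents}, that is, of indices $i$ with $w_i=1$ and $w_{i+1}=0$. These are the peaks of the path. For $w\in\{0,1\}^g$ put
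\[
\widetilde w=(w_1,\dots,w_g,1-w_g,\dots,1-w_1),\qquad \ell(w)=\sum_{i=1}^g(g+1-i)\,w_i .
\]
Finally, let $\Sigma_j$ be a uniformly random symmetric $j\times j$ matrix over $\F_q$ whose entries vanish at all positions $(i,i')$ with $i+i'\le j+1$.

\begin{theorem}[Theorem~\ref{thm:law}]\label{thm:B}
Let $w_1,\dots,w_g\in\{0,1\}$ be independent, with $w_i=1$ having probability $1/(1+q^{g+1-i})$. For random $F\in\cD_g$, the pair $(\nu(F),a(F))$ has the same law as
\[
\bigl(\nu(\widetilde w),\ \cork\Sigma_{\des(\widetilde w)}\bigr),
\]
where the matrices $\Sigma_j$ are independent of $w$.
\end{theorem}

Deleting the slopes $0$ and $1$ from $\nu(F)$ leaves the \emph{local-local part}, a symmetric polygon of height $2c$, where $c$ is the $p$-corank. The first two questions after \cite[Thm.~3.9]{CEZ} ask whether the multiplicity of a slope converges in law as $g\to\infty$, and what the law of the local-local part is. The next theorem answers both.

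\begin{theorem}[Corollary~\ref{cor:limit}]\label{thm:C}
Let $\xi$ be a symmetric polygon of height $2c$ without slopes $0$ and $1$. For $g\ge c$, the probability that the local-local part of $\nu(F)$ equals $\xi$ is
\[
\prod_{i=1}^g(1+q^{-i})^{-1}\sum_{w\in\{0,1\}^c:\ \nu(\widetilde w)=\xi}q^{-\ell(w)} .
\]
As $g\to\infty$ these laws converge in total variation to a probability measure. Hence the multiplicity of every slope in $(0,1)$ converges in law. Conditionally on the $p$-corank, the law of the local-local part does not depend on $g$.
\end{theorem}

\subsection{Method and earlier work}\label{sub:method}
\paragraph{\textbf{Descent along the slope filtration.}}
A break point of $\nu(F)$ determines an $F$-stable summand $N\subseteq M$, which is an attracting fixed point of $F$ on a Grassmannian. A Jacobian computation shows that the graded pieces of the resulting filtration are independent random Dieudonn\'e modules, glued by a uniformly random extension. The $a$-number is not additive in extensions, but its law depends only on the $a$-numbers of the pieces. This expresses the count for any polygon with a break point through counts of smaller height.

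\paragraph{\textbf{The isoclinic term.}}
In each height one polygon has no break point. Its count is what remains of the total, and the total is a problem about two subspaces over $\F_q$. It is therefore enough to check that the sums over words factor in the same way and have the same total.

\paragraph{\textbf{From counts to strata.}}
A smooth morphism to a stack of truncated displays converts the leading term of the count into the dimension of $\cA_{\nu,a}$. Purity gives a lower bound for the dimension of every component of $\cA_{\ge\nu,\ge a}$. The two numbers agree, which yields equidimensionality and the closure relations together.

\paragraph{\textbf{Relation with earlier work.}}
The Jacobian computation is a $\sigma$-linear form of the one used by Casselman for characters and Jacquet modules \cite{Ca}. Solving for the isoclinic term is the recursion of Harder and Narasimhan \cite{HN}; see also \cite{Re}. Kret \cite{Kr} expresses compact traces of Kottwitz functions through Dyck paths, and our formula for $\GL_h$, with the $a$-number ignored, is close to his. Dyck paths also count lattices over plane curve singularities \cite{KT}, and their corners are related there to numbers of generators \cite{ORS}. The deduction of closure relations from purity and a dimension bound follows Viehmann \cite{Vi} and Hamacher \cite{Ham}.

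The Ekedahl--Oort stratification refines the one by $a$-number. Its intersections with Newton strata can be computed case by case from class polynomials \cite{He}. See \cite{GLP} for $g=5$, and \cite{Mu,Sh} for the strata meeting the supersingular locus. We do not determine these finer intersections.

\subsection{External inputs and organization}
Theorems~\ref{thm:B} and~\ref{thm:C} use only the slope decomposition and standard facts about $p$-adic integration. Theorem~\ref{thm:A} also uses the Lang--Weil estimates \cite{LW} and five published results, which are stated at the start of Section~\ref{sec:strata}.

Section~\ref{sec:linear} contains the linear algebra of random extensions. Section~\ref{sec:descent} proves the descent formula, and Section~\ref{sec:law} solves the resulting recursion. Section~\ref{sec:strata} passes to the moduli space, and Section~\ref{sec:examples} gives examples.

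\subsection{Conventions}
We write $t=q^{-1}$ and $\Pi_g=\prod_{i=1}^g(1+t^i)$. The symbol $\tb nk$ is the Gaussian binomial coefficient in the variable $t$. Random elements of finite sets are uniform. The concatenation of polygons is denoted by $\oplus$, and $\nu^\vee$ is the polygon obtained by replacing each slope $\lambda$ of $\nu$ by $1-\lambda$. An \emph{inversion} of a word $w$ is a pair $i<j$ with $w_i>w_j$, and $\inv(w)$ is their number.

\section{Intersections in a random extension}\label{sec:linear}

The $a$-number is the dimension of an intersection of two subspaces. Here we compute its law when one subspace is moved by a random element of a unipotent radical. We then find random matrices whose coranks obey the same rule. All spaces in this section are over $\F_q$.

\subsection{Two products}
For $b,r\ge0$ let $\rho$ be the rank of a random $r\times b$ matrix. Given $\rho$, let $\kappa$ be the corank of a random symmetric matrix of size $b-\rho$. Define bilinear operations on $\R[z]$ by
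\[
z^b*z^r=\E\bigl[z^{b+r-\rho}\bigr],\qquad z^b\star z^r=\E\bigl[z^{b+r-\rho+\kappa}\bigr].
\]
If $b=1$, then $\rho=0$ with probability $t^r$, and in that case $\kappa=1$ with probability $t$. Hence
\begin{equation}\label{eq:z}
z*f=f(z)+(z-1)f(tz),\qquad z\star f=f(z)+(z-1)(1+tz)f(tz).
\end{equation}

In the next two lemmas $\Lambda$, $\Lambda'$ and $N$ are subspaces of a space $E$. We put $J=\Lambda\cap N$, $J'=\Lambda'\cap N$ and $b=\dim(J\cap J')$, and we assume
\begin{equation}\label{eq:compl}
\dim\Lambda+\dim\Lambda'=\dim E,\qquad \dim J+\dim J'=\dim N .
\end{equation}

\begin{lemma}\label{lem:extlin}
Suppose that the images of $\Lambda$ and $\Lambda'$ in $E/N$ meet in dimension $r$. For random $u\in1+\Hom(E/N,N)$ we have $\E[z^{\dim(u\Lambda\cap\Lambda')}]=z^b*z^r$.
\end{lemma}
\begin{proof}
The dimension in question is the corank of the map $\Lambda\to E/\Lambda'$, $x\mapsto ux$. This map is block triangular with respect to $J\subseteq\Lambda$ and $N/J'\subseteq E/\Lambda'$. By \eqref{eq:compl} its diagonal blocks are square. They do not depend on $u$ and have coranks $b$ and $r$, while the off-diagonal block is uniform. The corank is therefore $b+r-\rho$, where $\rho$ is the rank of the induced uniform map from the kernel of the second diagonal block to the cokernel of the first.
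\end{proof}

\begin{lemma}\label{lem:extsym}
Let $E$ be symplectic, $N$ isotropic and $\Lambda,\Lambda'$ Lagrangian. Let $\Lambda_0,\Lambda_0'$ be the induced Lagrangians of $N^\perp/N$, and put $r=\dim(\Lambda_0\cap\Lambda_0')$. Let $U\subseteq\Sp(E)$ be the group acting trivially on $N$ and on $N^\perp/N$. For random $u\in U$ we have $\E[z^{\dim(u\Lambda\cap\Lambda')}]=z^b\star z^r$.
\end{lemma}
\begin{proof}
\emph{Step 1. Reduction to $J=J'=0$.}
Put $I=J+J'$, and let $\Lambda^I$ be the image of $\Lambda\cap I^\perp$ in $I^\perp/I$. Since $\Lambda\cap\Lambda'\subseteq I^\perp$, there is a map $\Lambda\cap\Lambda'\to\Lambda^I\cap\Lambda'^I$, with kernel $J\cap J'$. It is surjective. Indeed, if $x\in\Lambda$ and $x'\in\Lambda'$ satisfy $x-x'=y'-y$ with $y\in J$ and $y'\in J'$, then $x+y=x'+y'$ lies in $\Lambda\cap\Lambda'$. The same applies to $u\Lambda$, because $u\Lambda\cap N=J$. Thus
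\[
\dim(u\Lambda\cap\Lambda')=b+\dim(u\Lambda^I\cap\Lambda'^I).
\]
By \eqref{eq:compl} the space $N/I$ has dimension $b$. It meets $\Lambda^I$ and $\Lambda'^I$ trivially, and the induced Lagrangians of $N^\perp/N$ are unchanged. Moreover, $U$ maps onto the analogous group for $N/I\subseteq I^\perp/I$. So we may assume that $\dim N=b$ and $J=J'=0$, and we must show that $\dim(u\Lambda\cap\Lambda')$ has the law of $r-\rho+\kappa$.

\emph{Step 2. Coordinates.}
Choose a complement $D$ to $\Lambda'\cap N^\perp$ in $\Lambda'$. Then $E=N\oplus E_0\oplus D$ with $E_0=(N\oplus D)^\perp$. The form identifies $N$ with $D^*$, and $\Lambda'=\Lambda_0'\oplus D$. An element $u\in U$ has the form
\[
u\xi=\xi+Y\xi+Z\xi\quad(\xi\in D),\qquad uy=y+Y^*y\quad(y\in E_0).
\]
Here $Y\colon D\to E_0$ is arbitrary, and $Y^*\colon E_0\to N$ is defined by $\langle\xi,Y^*y\rangle=-\langle Y\xi,y\rangle$. The map $Z\colon D\to N$ is subject only to the isotropy of $uD$. For fixed $Y$, the possible $Z$ form a coset of the space of symmetric bilinear forms on $D$; this holds in characteristic $2$ as well. In particular $U$ is transitive on the isotropic complements of $N^\perp$. After moving $\Lambda$ by an element of $U$, we may assume that $\Lambda=\Lambda_0\oplus D$.

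\emph{Step 3. The intersection.}
For $\xi\in D$ and $y\in\Lambda_0$, the vector $u(\xi+y)$ lies in $\Lambda'$ if and only if
\[
Y\xi+y\in\Lambda_0',\qquad Z\xi+Y^*y=0 .
\]
Put $R=\Lambda_0\cap\Lambda_0'$ and define $X\colon D\to R^*$ by $X\xi=\langle Y\xi,\cdot\rangle$. This map is uniform; let $\rho$ be its rank and $D_1$ its kernel. Since $R^\perp=\Lambda_0+\Lambda_0'$, the first condition is solvable exactly for $\xi\in D_1$. Fix a linear solution $y(\xi)$, depending only on $Y$. The others are $y(\xi)+y'$ with $y'\in R$.

The map $Y^*|_R$ has a kernel of dimension $r-\rho$, and its image is the annihilator of $D_1$. So the intersection has dimension $r-\rho+\cork s$, where
\[
s(\xi,\eta)=\langle\eta,Z\xi+Y^*y(\xi)\rangle\qquad(\xi,\eta\in D_1).
\]
The vectors $u(\xi+y(\xi))$ are mutually orthogonal and their components in $E_0$ lie in $\Lambda_0'$. This forces $s$ to be symmetric. Given $Y$, the map $Z$ is uniform in its coset, so $s$ is a uniform symmetric form on a space of dimension $b-\rho$.
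\end{proof}

\subsection{Triangular matrices}
Let $T_j$ be a random strictly upper triangular $j\times j$ matrix, and put
\[
A_j(z)=\E\bigl[z^{\cork T_j}\bigr],\qquad B_j(z)=\E\bigl[z^{\cork\Sigma_j}\bigr].
\]
Thus $A_0=B_0=1$ and $A_1=B_1=z$.

\begin{lemma}\label{lem:models}
For $j,j'\ge0$ we have $A_j*A_{j'}=A_{j+j'}$ and $A_j\star B_{j'}=B_{2j+j'}$.
\end{lemma}
\begin{proof}
The matrix $T_{j+j'}$ is block triangular with a uniform off-diagonal block, so the first identity follows as in Lemma~\ref{lem:extlin}. For the second, write
\[
\Sigma_{2j+j'}=\begin{pmatrix}0&0&T\\0&\Sigma&Y\\T^{\mathsf T}&Y^{\mathsf T}&Z\end{pmatrix}.
\]
The blocks are independent. Up to reversing its columns, $T$ has the law of $T_j$, and $\Sigma$ has the law of $\Sigma_{j'}$. The block $Y$ is uniform and $Z$ is uniform symmetric. Put $D=\ker T$ and $R=\ker\Sigma$, of dimensions $b$ and $r$. Let $X\colon D\to R^*$ be the uniform map induced by $Y$, with rank $\rho$ and kernel $D_1$.

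For a vector $(x_1,x_2,x_3)$ in the kernel, the first two block rows say that $x_3\in D_1$ and $x_2=y(x_3)+y'$. Here $y$ is a fixed linear solution of $\Sigma y(\xi)=-Y\xi$, and $y'\in R$. The last row is solvable for $x_1$ exactly when $Y^{\mathsf T}x_2+Zx_3$ vanishes on $D$, and then $x_1$ has $b$ free parameters. This condition is solvable for $y'$ exactly when $x_3$ lies in the kernel of the form
\[
\eta^{\mathsf T}Z\xi-y(\eta)^{\mathsf T}\Sigma\,y(\xi)\qquad(\xi,\eta\in D_1),
\]
and then $y'$ has $r-\rho$ free parameters. The form is uniform symmetric, so the corank has the law of $b+r-\rho+\kappa$.
\end{proof}

By \eqref{eq:z} and the case $j=1$ of the lemma, the $A_j$ and $B_j$ are polynomials in $z$ and $t$ which do not depend on the field. They satisfy
\begin{equation}\label{eq:rec}
A_{j+1}(z)=A_j(z)+(z-1)A_j(tz),\qquad B_{j+2}(z)=B_j(z)+(z-1)(1+tz)B_j(tz).
\end{equation}

\begin{lemma}\label{lem:leading}
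For $j\ge1$, the coefficient of $z^a$ in $B_j$ vanishes unless $1\le a\le j$. In that range it equals $t^{\lfloor a^2/4\rfloor}\bigl(C(j,a)+O(t)\bigr)$.
\end{lemma}
\begin{proof}
The vanishing is clear from \eqref{eq:rec}. Write the coefficient as $t^{\lfloor a^2/4\rfloor}c_{j,a}(t)$, with $c_{j,-1}=0$. For $a\ge1$, the recursion becomes
\[
c_{j+2,a}=(1-t^a)\,c_{j,a}+t^{\,a-1-\lfloor a/2\rfloor}(1-t)\,c_{j,a-1}+c_{j,a-2}.
\]
So all $c_{j,a}$ lie in $\Z[t]$. The exponent in the middle term is zero exactly for $a\le2$. At $t=0$ we obtain $c_{j,1}=1$ for $j\ge1$, then $c_{j+2,2}=c_{j,2}+1$ for $j\ge0$, and $c_{j+2,a}=c_{j,a}+c_{j,a-2}$ for $a\ge3$. By Pascal's rule, for $j\ge1$,
\[
c_{j,2i}(0)=\binom{\lfloor j/2\rfloor}{i}\quad(i\ge1),\qquad c_{j,2i+1}(0)=\binom{\lfloor (j-1)/2\rfloor}{i}\quad(i\ge0).
\]
These are the numbers \eqref{eq:C}.
\end{proof}

\subsection{Two Schubert counts}
We record two standard probabilities.

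\begin{lemma}\label{lem:schubert}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $h=h_1+h_2$ and $d=d_1+d_2$. A random subspace of dimension $d$ in $\F_q^h$ meets a fixed subspace of dimension $h_1$ in dimension $d_1$ with probability
\[
t^{d_1(h_2-d_2)}\tb{h_1}{d_1}\tb{h_2}{d_2}\Big/\tb hd .
\]
\item A random Lagrangian in $\F_q^{2g}$ meets a fixed isotropic subspace $N$ of dimension $h_1$ in dimension $d_1$ with probability
\[
t^{d_1(g-h_1)+\binom{d_1+1}2}\tb{h_1}{d_1}\,\Pi_{g-h_1}\big/\Pi_g .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), choose the intersection and the image in the quotient. There remain $q^{(h_1-d_1)d_2}$ subspaces. In (b), choose the intersection and the induced Lagrangian of $N^\perp/N$. With $e=h_1-d_1$, there remain $q^{e(g-h_1)+\binom{e+1}2}$ Lagrangians. Now use that $\F_q^h$ has $q^{d(h-d)}\tb hd$ subspaces of dimension $d$, and that $\F_q^{2g}$ has $q^{\binom{g+1}2}\Pi_g$ Lagrangians.
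\end{proof}

\section{Descent along the slope filtration}\label{sec:descent}

The pieces of the slope filtration of a polarized module are mostly unpolarized, so we treat both kinds of module at once. Proposition~\ref{prop:descent} moves the integral over modules with a given break point to a parabolic subgroup. Combined with Section~\ref{sec:linear}, it gives the recursion of Theorem~\ref{thm:recursion}.

\subsection{Random Dieudonn\'e modules}
Put $L=W[1/p]$. In the \emph{linear case}, $M=W^h$ and $G=\GL_h$. We let $\cD=\cD_{h,d}$ be the set of $\sigma$-linear maps $F\colon M\to M$ with $pM\subseteq FM$ and $\dim M/FM=d$. In the \emph{symplectic case}, $M=W^{2g}$, $G=\Sp_{2g}$ and $\cD=\cD_g$.

In both cases put $K=G(W)$. By the Cartan decomposition, $\cD=KF_0K$, where $F_0$ is $\sigma$ composed with a diagonal matrix with entries $1$ and $p$. Thus $\cD$ is compact and open in $G(L)F_0$. Its bi-invariant probability measure $\mu$ is a restriction of Haar measure. The functions $\nu(F)$ and $a(F)$ are locally constant and invariant under conjugation by $K$.

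Let a bar denote reduction modulo $p$, and consider the subspaces of $\bar M$ given by
\[
\Lambda_F=FM/pM=\ker\bar V,\qquad \Lambda_V=VM/pM=\ker\bar F .
\]
They have complementary dimensions, so $a(F)=\dim(\Lambda_F\cap\Lambda_V)$. In the symplectic case they are Lagrangian. Replacing $F$ by $kFk'$ with $k,k'\in K$ replaces them by $k\Lambda_F$ and $k'^{-1}\Lambda_V$. Hence they are independent and uniform under $\mu$.

For a polygon $\nu$ ending at $(h,d)$, respectively a symmetric polygon $\nu$ of height $2g$, put
\[
L_\nu(z)=\tb hd\int_{F\in\cD_{h,d},\ \nu(F)=\nu}z^{a(F)}\,d\mu,\qquad
S_\nu(z)=\Pi_g\int_{F\in\cD_g,\ \nu(F)=\nu}z^{a(F)}\,d\mu .
\]
For $g=0$ we have $S_\nu=1$. Lemma~\ref{lem:schubert} and the $q$-binomial theorem give the totals
\begin{equation}\label{eq:totals}
\sum_\nu L_\nu(z)=\sum_{a\ge0}t^{a^2}\tb{h-d}a\tb da z^a,\qquad \sum_\nu S_\nu(z)=\prod_{i=1}^g(1+t^iz).
\end{equation}

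\subsection{The descent formula}
Fix $h_1\ge1$, with $h_1<h$ in the linear case and $h_1\le g$ in the symplectic case. Suppose that $\nu(F)$ has a break point with abscissa $h_1$. By the slope decomposition over the perfect field $\F_q$, there is a unique $F$-stable direct summand $N(F)\subseteq M$ of rank $h_1$ whose slopes are smaller than all slopes of $M/N(F)$. In the symplectic case these slopes are less than $1/2$, so $N(F)$ is isotropic.

Let $N_0$ be a coordinate summand of rank $h_1$, isotropic in the symplectic case. Let $P\subseteq G$ be its stabilizer, and put $\cD_P=\cD\cap P(L)F_0$. This is the set of $F\in\cD$ which preserve $N_0$. Denote by $\mu_P$ the restriction of a right Haar measure of $P(L)$ to $\cD_P$, normalized to have mass one. It is invariant under $P(W)$ on both sides. By the Iwasawa decomposition,
\begin{equation}\label{eq:iwasawa}
\mu\text{ is the image of }dk\otimes\mu_P\text{ under }K\times\cD_P\to\cD,\quad (k,F)\mapsto kF .
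\end{equation}
Let $\cD_P^+\subseteq\cD_P$ be the open subset on which $N(F)$ is defined and equal to $N_0$.

\begin{proposition}\label{prop:descent}
Let $f$ be a continuous function on $\cD$ which is invariant under conjugation by $K$. Suppose that $f(F)=0$ unless $\nu(F)$ has a break point with abscissa $h_1$. Then
\[
\int_{\cD}f\,d\mu=\int_{\cD_P^+}f\,d\mu_P .
\]
\end{proposition}
\begin{proof}
\emph{Step 1. Two charts.}
Let $U^-$ consist of the $W$-points of the opposite unipotent radical which are trivial modulo $p$, and let $du$ be its Haar probability measure. The map $u\mapsto uN_0$ is a bijection from $U^-$ onto the set of summands congruent to $N_0$ modulo $p$, isotropic in the symplectic case. Put $n=\#(G/P)(\F_q)$, and consider the $\Q_p$-analytic maps
\[
\phi_1,\phi_2\colon U^-\times\cD_P^+\to\cD,\qquad \phi_1(u,F)=uF,\qquad \phi_2(u,F)=uFu^{-1}.
\]
The map $\phi_1$ is an open embedding, and $\phi_1^*\mu=n^{-1}du\otimes\mu_P$ by \eqref{eq:iwasawa}. By the uniqueness of $N(F)$, the map $\phi_2$ is a bijection onto the set of $F$ for which $N(F)$ is defined and congruent to $N_0$ modulo $p$.

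\emph{Step 2. The Jacobians.}
We claim that $\phi_2^*\mu=\phi_1^*\mu$. Both measures are invariant under left translation of $u$, so it suffices to compare Jacobians at points $(1,F)$. Let $\mathfrak g$, $\mathfrak p$ and $\mathfrak u^-$ be the Lie algebras over $L$, viewed as $\Q_p$-vector spaces. Identify the tangent space of $\cD$ at $F$ with $\mathfrak g$ by right translation. For $X\in\mathfrak u^-$ and $Y\in\mathfrak p$ we have
\[
d\phi_1(X,Y)=X+Y,\qquad d\phi_2(X,Y)=X-FXF^{-1}+Y .
\]
The ratio of the two Jacobians is $\det_{\Q_p}(1-\Ad F\mid\mathfrak g/\mathfrak p)$. Now $\mathfrak g/\mathfrak p$ is a subisocrystal of $\Hom(N_0,M/N_0)[1/p]$, and all slopes of the latter are positive because $F\in\cD_P^+$. Thus $\Ad F$ is topologically nilpotent on $\mathfrak g/\mathfrak p$, and the determinant is a unit. This proves the claim.

\emph{Step 3. Conclusion.}
Conjugation by $K$ preserves $f$ and $\mu$, and it permutes the $n$ possible reductions of $N(F)$ transitively. Therefore
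\[
\int_\cD f\,d\mu=n\int_{U^-\times\cD_P^+}(f\circ\phi_2)\,\phi_2^*\mu=\int_{\cD_P^+}f\,d\mu_P .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:recursion}
Let $\nu$ have a break point at $(h_1,d_1)$, and let $\nu_1$ be its part to the left of this point.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\nu=\nu_1\oplus\nu_2$ and $\nu_2$ ends at $(h_2,d_2)$, then
\[
L_\nu=t^{d_1(h_2-d_2)}\,L_{\nu_1}*L_{\nu_2}.
\]
\item If $\nu$ is symmetric of height $2g$ and $h_1\le g$, write $\nu=\nu_1\oplus\nu_2\oplus\nu_1^\vee$. Then
\[
S_\nu=t^{d_1(g-h_1)+\binom{d_1+1}2}\,L_{\nu_1}\star S_{\nu_2}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
An element $F\in\cD_P$ induces a Dieudonn\'e module structure $F_1$ on $N_0$. It also induces a structure $F_2$ on $M/N_0$ in case (i), and on $N_0^\perp/N_0$ in case (ii). We have $F\in\cD_P^+$ and $\nu(F)=\nu$ if and only if $\nu(F_1)=\nu_1$ and $\nu(F_2)=\nu_2$. By Proposition~\ref{prop:descent}, it remains to find the joint law of $F_1$, $F_2$ and $a(F)$ under $\mu_P$.

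\emph{Step 1. The dimension of $F_1$.}
The subspace $\Lambda_V$ is the same for $F$ and $kF$, so by \eqref{eq:iwasawa} it is uniform under $\mu_P$. Since $\dim N_0/FN_0=\dim(\Lambda_V\cap\bar N_0)$, the probability that $F_1\in\cD_{h_1,d_1}$ is given by Lemma~\ref{lem:schubert}.

\emph{Step 2. The graded pieces.}
Condition on $F_1\in\cD_{h_1,d_1}$. The law of $(F_1,F_2)$ is then invariant on both sides under the $W$-points of the Levi quotient of $P$. It is supported on one double coset of that group. Hence $F_1$ and $F_2$ are independent, each with its bi-invariant law.

\emph{Step 3. The extension.}
Any $F$-stable direct summand $N\subseteq M$ is stable under $V$. The descriptions of $\Lambda_F$ and $\Lambda_V$ as kernels give
\[
\Lambda_F\cap\bar N=FN/pN,\qquad \Lambda_V\cap\bar N=VN/pN .
\]
Apply this to $N_0$, and in case (ii) also to $N_0^\perp$. It shows that $\Lambda_F$, $\Lambda_V$ and $\bar N_0$ satisfy \eqref{eq:compl}, with $b=a(F_1)$ and $r=a(F_2)$ in the notation of Section~\ref{sec:linear}.

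Let $u$ be a Haar random $W$-point of the unipotent radical of $P$. Replacing $F$ by $uF$ preserves $\mu_P$, $F_1$, $F_2$ and $\Lambda_V$, and it replaces $\Lambda_F$ by $\bar u\Lambda_F$. By Lemmas~\ref{lem:extlin} and~\ref{lem:extsym}, the expectation of $z^{a(F)}$ given $(F_1,F_2)$ is $z^{a(F_1)}*z^{a(F_2)}$ in case (i), and $z^{a(F_1)}\star z^{a(F_2)}$ in case (ii).

The Gaussian coefficients and the factors $\Pi$ in Lemma~\ref{lem:schubert} cancel against the normalizations of $L_\nu$ and $S_\nu$, and the two formulas follow.
\end{proof}

\section{The joint distribution}\label{sec:law}

Theorem~\ref{thm:recursion} and the totals \eqref{eq:totals} determine all $L_\nu$ and $S_\nu$. We show that the sums over words satisfy the same relations, and then read off their leading terms and their limit.

\subsection{Words}
\begin{lemma}\label{lem:cut}
Let $\nu=\nu_1\oplus\nu_2$ have a break point at the junction. The words with hull $\nu$ are the concatenations $w'w''$ with $\nu(w')=\nu_1$ and $\nu(w'')=\nu_2$. For these words, $\des(w'w'')=\des(w')+\des(w'')$.
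\end{lemma}
\begin{proof}
A word has hull $\nu$ exactly when its path lies on or above $\nu$ and passes through all vertices of $\nu$. This gives the first assertion. At a break point, the letter on the left is at most the slope on the left, and the letter on the right is at least the slope on the right. These two letters are therefore $0$ and $1$, in this order, and do not form a descent.
\end{proof}

\begin{lemma}\label{lem:wordtotals}
For $c,d,g\ge0$ we have
\[
\sum_w t^{\inv(w)}A_{\des(w)}(z)=\sum_{a\ge0}t^{a^2}\tb ca\tb da z^a,\qquad
\sum_{w\in\{0,1\}^g}t^{\ell(w)}B_{\des(\widetilde w)}(z)=\prod_{i=1}^g(1+t^iz),
\]
where the first sum is over the words with $c$ zeros and $d$ ones.
\end{lemma}
\begin{proof}
Call the first sum $E_{c,d}$. Both sides equal $1$ if $cd=0$. Otherwise, sort the words by their first letter. A leading $0$ changes neither statistic. A leading $1$ adds $c$ inversions, and it adds a descent if the next letter is $0$. By \eqref{eq:rec},
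\[
E_{c,d}(z)-E_{c-1,d}(z)=t^c\bigl(E_{c,d-1}(z)+(z-1)E_{c-1,d-1}(tz)\bigr).
\]
Substitute the claimed formula. By the two $q$-Pascal rules, the coefficient of $z^a$ on each side is $t^{c+a^2-a}\tb{c-1}{a-1}\tb da$. The first identity follows by induction.

Call the second sum $E_g$, so that $E_0=1$ and $E_1=1+tz$. Let $g\ge2$. A leading $0$ in $w$ changes neither statistic. A leading $1$ adds $g$ to $\ell(w)$, and it adds two descents to $\widetilde w$ if the next letter is $0$. Thus
\[
E_g(z)=(1+t^g)E_{g-1}(z)+t^g(z-1)(1+tz)E_{g-2}(tz).
\]
By induction $(1+tz)E_{g-2}(tz)=E_{g-1}(z)$, and so $E_g=(1+t^gz)E_{g-1}$.
\end{proof}

\begin{theorem}\label{thm:law}
For every polygon, respectively every symmetric polygon $\nu$, we have
\[
L_\nu(z)=\sum_{w:\ \nu(w)=\nu}t^{\inv(w)}A_{\des(w)}(z),\qquad
S_\nu(z)=\sum_{w:\ \nu(\widetilde w)=\nu}t^{\ell(w)}B_{\des(\widetilde w)}(z).
\]
\end{theorem}
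\begin{proof}
\emph{Step 1. The linear case.}
We use induction on the height. If $\nu$ has a break point, cut the words there as in Lemma~\ref{lem:cut}. In the notation of Theorem~\ref{thm:recursion}(i),
\[
\inv(w'w'')=d_1(h_2-d_2)+\inv(w')+\inv(w'').
\]
The formula for $\nu$ now follows from that theorem, the induction hypothesis and Lemma~\ref{lem:models}. Exactly one polygon ending at $(h,d)$ has no break point. The formula holds for it too, because the sums of the two sides over all $\nu$ agree by \eqref{eq:totals} and Lemma~\ref{lem:wordtotals}.

\emph{Step 2. The symplectic case.}
We use induction on $g$. If $\nu$ is not supersingular, it has a break point $(h_1,d_1)$ with $h_1\le g$. By Lemma~\ref{lem:cut}, the words with $\nu(\widetilde w)=\nu$ are the $w=w'w''$ with $\nu(w')=\nu_1$ and $\nu(\widetilde{w''})=\nu_2$. Reversing a word and exchanging its letters preserves the number of descents, so
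\[
\des(\widetilde w)=2\des(w')+\des(\widetilde{w''}).
\]
Since $\sum_{i\le h_1}(h_1-i)w'_i=\inv(w')+\binom{d_1}2$, we also have
\[
\ell(w)=d_1(g-h_1)+\binom{d_1+1}2+\inv(w')+\ell(w'').
\]
The formula for $\nu$ follows from Theorem~\ref{thm:recursion}(ii), Step~1, the induction hypothesis and Lemma~\ref{lem:models}. The supersingular case again follows from the totals.
\end{proof}
\noindent The random word of Theorem~\ref{thm:B} equals $w$ with probability $t^{\ell(w)}/\Pi_g$. So the second formula is that theorem.

\subsection{Leading terms and the limit}
For a symmetric polygon $\nu$ put $e(\nu,a)=\ell(\nu)+\lfloor a^2/4\rfloor$.

\begin{corollary}\label{cor:leading}
The probability that $F\in\cD_g$ has invariants $(\nu,a)$ is a rational function of $t$ which does not depend on the field. It is zero unless $(\nu,a)$ is admissible, and then it equals
\[
t^{e(\nu,a)}\bigl(C(\alpha(\nu),a)+O(t)\bigr).
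\]
\end{corollary}
\begin{proof}
If $\nu$ is ordinary, the only word with hull $\nu$ is $0^g1^g$, and the assertion is clear. Assume that $\nu$ is not ordinary. Then every word with hull $\nu$ has a descent.

By Lemma~\ref{lem:cut}, the descents can be counted on each segment of $\nu$ separately. On a segment of width $h$ and rise $d$ there are at most $\min(d,h-d)$ of them. If $\lambda_1,\dots,\lambda_{2g}$ are the slopes, this gives
\[
\des(\widetilde w)\le\sum_i\min(\lambda_i,1-\lambda_i)=\alpha(\nu).
\]
With Lemma~\ref{lem:leading}, this proves the vanishing.

We have $\ell(w)=\sum_{i\le g}(w_1+\dots+w_i)$. Hence $\ell(w)\ge\ell(\nu)$, with equality only for the word whose path is $i\mapsto\lceil\nu(i)\rceil$. This path is symmetric and has hull $\nu$. On a segment of slope at most $1/2$, its word ends in $0$ and has no two consecutive ones, so each $1$ starts a descent. On a segment of slope at least $1/2$, it starts with $1$ and has no two consecutive zeros, so each $0$ ends a descent. This word therefore has exactly $\alpha(\nu)$ descents. By Lemma~\ref{lem:leading} it contributes the stated leading term, and all other words contribute $O(t^{e(\nu,a)+1})$.
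\end{proof}

\begin{corollary}\label{cor:limit}
Theorem~\ref{thm:C} holds.
\end{corollary}
\begin{proof}
The words $w\in\{0,1\}^g$ for which $\nu(\widetilde w)$ has local-local part $\xi$ are the words $0^{g-c}w'$ with $\nu(\widetilde{w'})=\xi$. For them $\ell(w)=\ell(w')$. So the probability of $\xi$ is $S_\xi(1)/\Pi_g$, which is the stated formula. The sum of $S_\xi(1)$ over all $\xi$ with $c\le g$ is $\Pi_g$, and these products have a finite limit $\Pi_\infty$. Hence the limits $S_\xi(1)/\Pi_\infty$ add up to $1$, which gives convergence in total variation. The last assertion holds because $S_\xi(1)$ does not depend on $g$.
\end{proof}

\section{The strata of the moduli space}\label{sec:strata}

We first transfer Corollary~\ref{cor:leading} to $\cA$ through a variety of truncated Dieudonn\'e modules. Purity then gives the closure relations, and the irreducibility of central leaves gives the number of components.

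For a perfect field $k$, let $\cD_g(k)$ be defined as before over $W(k)$. Let $K_n(k)$ be the kernel of $\Sp_{2g}(W(k))\to\Sp_{2g}(W_n(k))$. A \emph{central leaf} is the locus in $\cA$ on which the quasi-polarized Dieudonn\'e module lies in a given isomorphism class \cite{O3}. We write $L^{(n)}G$ for the smooth group with points $G(W_n(\cdot))$. Besides the semicontinuity of Newton polygons \cite{Ka}, we use the following results.

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=3em]
\item (Hoff \cite{Ho}, main theorem, at hyperspecial level.) Let $m>n\ge1$. Let $Y'$ be the $\F_p$-scheme of pairs consisting of a Lagrangian Hodge filtration on the standard module and an $n$-truncated divided Frobenius which is a symplectic similitude. It is an $L^{(n)}\GSp_{2g}$-torsor over the Lagrangian Grassmannian. The truncated display of the universal abelian scheme defines a smooth morphism $\cA\to[L^{(m)}\GSp_{2g}\backslash Y']_{\Fb}$.
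\item (Vasiu \cite[Main Thm.~A]{Va}.) There is $n_0$, depending only on $p$ and $g$, such that $xF$ is conjugate to $F$ under $\Sp_{2g}(W(\Fb))$ for all $F\in\cD_g(\Fb)$ and $x\in K_{n_0}(\Fb)$.
\item (The integral Manin problem; see \cite{VW}.) Every element of $\cD_g(\Fb)$ is the Dieudonn\'e module of a point of $\cA$.
\item (Yang \cite{Ya}, refining \cite{dJO}.) Let $Z\subseteq\cA$ be closed and irreducible, and let $\beta$ be a break point of its generic Newton polygon. The closed subset of $Z$ on which the polygon passes strictly above $\beta$ is empty or of pure codimension one.
\item (Chai and Oort \cite{CO}.) Every non-supersingular central leaf in $\cA$ is irreducible.
\end{enumerate}

\subsection{Truncated Dieudonn\'e modules}
The following form of (F1) keeps the polarization itself, rather than its class up to scalars.

\begin{proposition}\label{prop:model}
Let $n>n_0$. There are a smooth geometrically irreducible $\F_p$-variety $Y$, a connected smooth group $H$ acting on it, an $H$-torsor $\pi\colon\widetilde\cA\to\cA$, and a smooth surjective equivariant morphism $\psi\colon\widetilde\cA\to Y_{\Fb}$, with the following properties.
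\begin{enumerate}[label=\textup{(\alph*)}]
\item $Y(k)=K_n(k)\backslash\cD_g(k)$ for every perfect field $k$ of characteristic $p$.
\item If $y\in Y(\Fb)$ is the coset of $F$, then $\pi(\psi^{-1}(y))$ is the central leaf of $F$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Y\subseteq Y'$ be the locus where the divided Frobenius has multiplier $1$. It is an $L^{(n)}\Sp_{2g}$-torsor over the Lagrangian Grassmannian. Over a perfect field, the Hodge filtration of $F$ is $\Lambda_V$ and the divided Frobenius is $V^{-1}\colon VM\to M$. This gives (a). Let $H\subseteq L^{(m)}\GSp_{2g}$ be the connected group of similitudes whose multiplier is $1$ modulo $p^n$. It preserves $Y$.

By (F1), the torsor of bases of the $m$-truncated display which are symplectic up to a scalar maps smoothly to $Y'_{\Fb}$. The principal polarization assigns to each such basis its scalar $v$. The multiplier of the corresponding point of $Y'$ is $(\sigma(v)/v)^{\pm1}$ modulo $p^n$. On the preimage of $Y$, the class of $v$ modulo $p^n$ is therefore fixed by $\sigma$, hence locally constant. Let $\widetilde\cA$ be the open part of this preimage on which that class is $1$. It is an $H$-torsor over $\cA$ and is smooth over $Y_{\Fb}$.

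A basis in $\psi^{-1}(y)$ is congruent modulo $p^n$ to a symplectic basis of the full Dieudonn\'e module. In the latter basis the Frobenius lies in $K_{n-1}F$. By (F2), the underlying point of $\cA$ is on the central leaf of $F$. Conversely, every point of this leaf has a symplectic basis in which the Frobenius is $F$. This proves (b), and $\psi$ is surjective by (F3).
\end{proof}

Let $Y_{\nu,a}\subseteq Y$ be the set of cosets with invariants $(\nu,a)$, so that
\[
\psi^{-1}(Y_{\nu,a})=\pi^{-1}(\cA_{\nu,a}).
\]
Since $\psi$ is open and surjective, $Y_{\nu,a}$ is locally closed. It is Galois stable, hence defined over $\F_p$. The maps $\pi$ and $\psi$ are smooth surjections between irreducible varieties. Thus $Y_{\nu,a}$ and $\cA_{\nu,a}$ have the same codimension, and one is equidimensional if and only if the other is.

\begin{corollary}\label{cor:dim}
The set $\cA_{\nu,a}$ is nonempty exactly when $(\nu,a)$ is admissible. In that case it has codimension $e(\nu,a)$, and $Y_{\nu,a}$ has exactly $C(\alpha(\nu),a)$ geometric irreducible components of maximal dimension.
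\end{corollary}
\begin{proof}
The measure $\mu$ induces the uniform measure on $Y(\F_q)$. So Corollary~\ref{cor:leading} computes $\#Y_{\nu,a}(\F_q)/\#Y(\F_q)$ for every power $q$ of $p$. The assertions follow from the Lang--Weil estimates.
\end{proof}

\subsection{Closure relations}
For $0\le a\le g$ let $\nu_a$ be the symmetric polygon with slopes $0$, $1/2$ and $1$ of multiplicities $g-a$, $2a$ and $g-a$. A symmetric polygon has slopes at most $1/2$ on $[0,g]$. Hence $\alpha(\nu)\ge a$ implies $\nu\ge\nu_a$. We also have
\begin{equation}\label{eq:nua}
\ell(\nu_a)=\sum_{i=1}^a\lceil i/2\rceil=\binom{a+1}2-\Bigl\lfloor\frac{a^2}4\Bigr\rfloor .
\end{equation}

\begin{lemma}\label{lem:purity}
If $(\nu,a)$ is admissible, then every irreducible component of $\cA_{\ge\nu,\ge a}$ has codimension at most $e(\nu,a)$.
\end{lemma}
\begin{proof}
Let $x$ be a closed point lying on only one component of $\cA_{\ge\nu,\ge a}$. It suffices to find an irreducible closed subset of $\cA_{\ge\nu,\ge a}$ through $x$ of codimension at most $e(\nu,a)$.

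\emph{Step 1. The $a$-number condition.}
The $a$-number is the dimension of the intersection of two Lagrangian subbundles of de Rham cohomology, the Hodge filtration and the conjugate filtration. Locally it is therefore the corank of a symmetric matrix. So the locus of $a$-number at least $a$ has a component $Z_0\ni x$ of codimension at most $\binom{a+1}2$. By Corollary~\ref{cor:dim}, all Newton polygons on $Z_0$ satisfy $\alpha\ge a$, so they lie on or above $\nu_a$.

\emph{Step 2. Raising the polygon.}
For an irreducible closed set $Z$ with $x\in Z\subseteq Z_0$, let $\nu_Z$ be its generic polygon, and put
\[
n(Z)=\#\{(i,j)\in\Z^2:\ 1\le i\le g,\ \nu_Z(i)\le j<\nu(i)\}.
\]
Since $\nu_{Z_0}\ge\nu_a$ and $\nu\ge\nu_a$, we have $n(Z_0)\le\ell(\nu)-\ell(\nu_a)$.

Suppose that $\nu_Z\not\ge\nu$. As $\nu$ is convex, some break point $\beta$ of $\nu_Z$ lies strictly below $\nu$. By symmetry we may take its abscissa to be at most $g$. The polygon of $x$ passes strictly above $\beta$. By (F4), there is an irreducible closed set $Z'\subset Z$ of codimension one which contains $x$ and whose generic polygon passes strictly above $\beta$. Then $n(Z')<n(Z)$.

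Starting from $Z_0$, this process stops after at most $\ell(\nu)-\ell(\nu_a)$ steps, at a subset of $\cA_{\ge\nu,\ge a}$. By \eqref{eq:nua}, its codimension is at most
\[
\binom{a+1}2+\ell(\nu)-\ell(\nu_a)=e(\nu,a).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:closure}
If $(\nu,a)$ is admissible, then $\cA_{\nu,a}$ has pure codimension $e(\nu,a)$ and is dense in $\cA_{\ge\nu,\ge a}$.
\end{theorem}
\begin{proof}
Let $(\nu',a')\ne(\nu,a)$ be admissible, with $\nu'\ge\nu$ and $a'\ge a$. If $\nu'\ne\nu$, then $\ell(\nu')>\ell(\nu)$, because a symmetric polygon is determined by the numbers $\lceil\nu(i)\rceil$, $i\le g$. If $\nu'=\nu$, then $a'>a\ge1$, and so $\lfloor a'^2/4\rfloor>\lfloor a^2/4\rfloor$. In both cases $e(\nu',a')>e(\nu,a)$.

By Corollary~\ref{cor:dim}, the complement of $\cA_{\nu,a}$ in $\cA_{\ge\nu,\ge a}$ thus has codimension greater than $e(\nu,a)$. By Lemma~\ref{lem:purity} it contains no component of $\cA_{\ge\nu,\ge a}$, so $\cA_{\nu,a}$ is dense. Its components have codimension at most $e(\nu,a)$ by the same lemma, and at least $e(\nu,a)$ by Corollary~\ref{cor:dim}.
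\end{proof}

\subsection{Irreducible components}
\begin{theorem}\label{thm:components}
If $(\nu,a)$ is admissible and $\nu$ is not supersingular, then $\cA_{\nu,a}$ has exactly $C(\alpha(\nu),a)$ irreducible components.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:closure}, $Y_{\nu,a}$ is equidimensional. By Corollary~\ref{cor:dim} it has $C(\alpha(\nu),a)$ geometric components in all. Each component $Z$ is stable under the connected group $H$. Hence $\psi^{-1}(Z)=\pi^{-1}(\cA_Z)$ for a closed subset $\cA_Z\subseteq\cA_{\nu,a}$ of the same codimension as $Z$. These subsets cover $\cA_{\nu,a}$, and two of them meet in smaller dimension. It remains to show that each $\cA_Z$ is irreducible.

Let $O_1$ and $O_2$ be nonempty open subsets of $\cA_Z$. Since $\psi$ is smooth, the sets $\psi(\pi^{-1}O_i)$ are open in $Z$. As $Z$ is irreducible, they have a common $\Fb$-point $y$. By Proposition~\ref{prop:model}(b), the central leaf of $y$ lies in $\cA_Z$ and meets both $O_1$ and $O_2$. This leaf is irreducible by (F5), so $O_1\cap O_2$ is nonempty.
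\end{proof}
\noindent Together with Corollary~\ref{cor:dim} and Theorem~\ref{thm:closure}, this completes the proof of Theorem~\ref{thm:A}.

\section{Examples}\label{sec:examples}

We work out the count in dimension three, compare the supersingular case with Harashita's theorem, and exhibit the first reducible non-supersingular strata.

\subsection{Abelian threefolds}
The recursion \eqref{eq:rec} gives
\[
B_2=(1-t)z+tz^2,\qquad B_3=(1-t)z+t(1-t)z^2+t^2z^3 .
\]
For $g=3$, Theorem~\ref{thm:law} yields the following table, in which exponents on slopes denote multiplicities.
\begin{center}
\begin{tabular}{lll}
\toprule
Slopes of $\nu$ & Words $\widetilde w$ & $S_\nu(z)$\\
\midrule
$0^3,\,1^3$ & $000111$ & $1$\\
$0^2,\,(1/2)^2,\,1^2$ & $001011$ & $tz$\\
$0,\,(1/2)^4,\,1$ & $010101$, $011001$ & $t^2z+t^3z^2$\\
$(1/3)^3,\,(2/3)^3$ & $100110$ & $t^3(1-t)z+t^4z^2$\\
$(1/2)^6$ & $101010$, $110100$, $111000$ & $t^4z+t^5z^2+t^6z^3$\\
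\bottomrule
\end{tabular}
\end{center}
The last column adds up to $(1+tz)(1+t^2z)(1+t^3z)$, as \eqref{eq:totals} requires. For every $g\ge3$, a random module of $p$-corank $3$ has local-local slopes $1/3$ and $2/3$ with probability $1/\bigl((1+t)(1+t^2)\bigr)$.

\subsection{The supersingular locus}
For the supersingular polygon, $\alpha(\nu)=g$ and $\ell(\nu)=\binom{g+1}2-\lfloor g^2/4\rfloor$. Theorem~\ref{thm:A}(i) gives
\[
\dim\cA_{\nu,a}=\Bigl\lfloor\frac{g^2}4\Bigr\rfloor-\Bigl\lfloor\frac{a^2}4\Bigr\rfloor=\Bigl\lfloor\frac{g^2-a^2+1}4\Bigr\rfloor ,
\]
which is the formula of \cite{Ha}. Part (iii) does not apply here, since supersingular leaves are finite sets. The number of components involves class numbers and is computed in \cite{Ha}.

\subsection{Reducible strata}
If $g\le4$ and $\nu$ is not supersingular, then $\alpha(\nu)\le3$, and every nonempty $\cA_{\nu,a}$ is irreducible. This fails for $g=5$. Let $\nu$ have slopes $2/5$ and $3/5$, so that $\ell(\nu)=8$ and $\alpha(\nu)=4$. For $a=1,2,3,4$, the strata $\cA_{\nu,a}$ have dimensions $7,6,5,3$. The one with $a=2$ has two irreducible components, and the other three are irreducible.

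\end{document}
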